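# Non-strictly nested diamonds, directed Anosov representations, and a question of Minsky

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim, Tan and Zhang proved that a representation is directed Anosov if it nests a family of diamonds along a path-symmetric graph, with the endpoints in positive position. We remove both the hypothesis on the graph and the hypothesis on the endpoints, and obtain a necessary and sufficient condition. In their setting we obtain an explicit growth rate.

We also settle two questions raised in their paper. In odd rank, every primitive stable representation of a free group into $\mathrm{PSL}_2(\mathbb R)$ is weakly positive, and indeed Schottky. This answers a question of Minsky. Finally, their positive-quadruple criterion for primitive stability fails in every dimension $n\ge4$.

## 1. Known results and new results

Let $V$ be a real vector space of dimension $n\ge2$. Put $\alpha_k(g)=\log(\sigma_k(g)/\sigma_{k+1}(g))$, where the $\sigma_k$ are the singular values.

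Let $\Lambda=(A,E)$ be a finite directed graph and let $f:A\to\mathrm{PGL}(V)$. For a directed path $p=(a_0,\dots,a_m)$ put $|p|=m$ and $f(p)=f(a_0)\cdots f(a_{m-1})$. We say that $f$ is *Anosov on* a set of paths if there are $\kappa,\kappa'>0$ with
$$\alpha_k(f(p))\ge\kappa|p|-\kappa'\qquad(1\le k<n)$$
for all paths in the set. It is *uniformly Anosov* if it is Anosov on the set of all paths.

Suppose $f=\rho\circ R$, where $R:A\to\Gamma$ and $\rho$ is a representation of $\Gamma$. If $f$ is uniformly Anosov, then $\rho$ is $(R,\Lambda)$-directed Anosov in the sense of [KTZ]. The two notions agree when directed sequences are uniform quasi-geodesics in $\Gamma$.

A *diamond* with *endpoints* $F,H$ is a set of flags $\{\Phi:(F,\Phi,H,K)\text{ is positive}\}$, where $(F,H,K)$ is a positive triple. A *nested system* for $f$ is a family of diamonds $D_a$, with endpoints $F_a,H_a$, such that
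$$f(a)D_b\subset D_a\qquad\text{for all }(a,b)\in E.$$
It is *weakly positive* if moreover each quadruple $(F_a,f(a)F_b,f(a)H_b,H_a)$ is positive up to switching $F_b$ and $H_b$. This forces $f(a)\overline{D_b}\subset D_a$ [KTZ, §3.4].

### Previous work

The main theorem of Kim–Tan–Zhang extends work of Burelle–Treib [BT].

**Theorem** [KTZ, Theorem 1.3]. *Suppose $\Lambda$ is path-symmetric, meaning that a path from $a$ to $b$ exists whenever one from $b$ to $a$ does. If $\rho\circ R$ has a weakly positive system, then $\rho$ is $(R,\Lambda)$-directed Anosov.*

Wang [Wa] placed this notion in the theory of Anosov representations over subflows. The multicone criteria of [ABY, BG, BPS] characterize domination by the existence of strictly invariant multicones. Removing path-symmetry alone is within reach of those methods, but they do not decide what happens for a given non-strictly invariant family. For $\mathrm{SL}_2(\mathbb R)$, Avila–Bochi–Yoccoz [ABY] showed that, on the boundary of a component of the hyperbolic locus, hyperbolicity fails through a non-hyperbolic periodic product or a heteroclinic connection. Condition (i) below is modelled on their result.

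Primitive stable representations $\mathbb F_2\to\mathrm{PGL}_2(\mathbb R)$ are weakly positive [KTZ, Theorem A.1]. For even $d$, Minsky [Mi] constructed non-discrete primitive stable representations $\mathbb F_d\to\mathrm{PSL}_2(\mathbb R)$; see also [Na] and [CV, §5.2]. Existence in rank three is recorded in [KTZ] as a long-standing question of Minsky. To my knowledge, the question for $\mathrm{PSL}_2(\mathbb R)$ was open in every odd rank.

### The exact criterion

Given a nested system, define its *contact graph* as follows. The vertices are the pairs $(a,W)$, where $W$ is one of the subspaces $F_a^{(j)},H_a^{(j)}$ with $1\le j<n$. There is an edge $(a,W)\to(b,W')$ when $(a,b)\in E$ and $f(a)W'=W$.

- A *component* is a strongly connected component of the contact graph that contains an edge.
- A component is *full* if, for each of its edges, $f(a)$ maps the whole endpoint flag to which $W'$ belongs onto the endpoint flag to which $W$ belongs.
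- A *contact path* is the projection to $\Lambda$ of a path inside a component.
- A *contact cycle* is the projection of a closed path of positive length in the contact graph.

For loxodromic $g$, let $g_+$ and $g_-$ be its attracting and repelling flags. Put $N=2^{n-1}|A|$.

**Theorem A.** *Let $\Lambda$ be any finite directed graph, and let $f$ have a nested system. Then $f$ is uniformly Anosov if and only if both of the following hold.*

*(i) For all contact cycles $c,c'$ and all paths $p$ from the base vertex of $c$ to that of $c'$, with $|c|,|c'|,|p|\le N$, the elements $f(c),f(c')$ are loxodromic and $f(c)_-$ is transverse to $f(p)f(c')_+$.*

*(ii) $f$ is Anosov on the contact paths of each component that is not full.*

*In particular, if there is no contact cycle, then $f$ is uniformly Anosov. If all components are full, the finite test (i) is necessary and sufficient.*

For a weakly positive system the contact graph has no edges at all, so Theorem A contains the theorem of [KTZ]. Condition (ii) concerns only block triangular products, and I do not reduce it to a finite test.

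Let $B_k$ be the $k$-th Labourie cross ratio [KTZ, §3.1]. For $e=(a,b)$ put $B_k(e)=B_k(H_a,F_a,f(a)F_b,f(a)H_b)$.

**Theorem B.** *For any nested system there is $C$, depending only on the diamonds and the inner product, such that every path $p$ satisfies*
$$\alpha_k(f(p))\ \ge\ \sum_e\log\coth\big(\tfrac14|\log B_k(e)|\big)-C .$$
*The sum runs, with multiplicity, over the edges $(a,b)$ of $p$ with $f(a)\overline{D_b}\subset D_a$. For a weakly positive system these are all the edges of $p$.*

The rate is attained by the powers of $\left(\begin{smallmatrix}\cosh t&\sinh t\\ \sinh t&\cosh t\end{smallmatrix}\right)$.

### The converse in odd rank

A representation of $\mathbb F_d$ is *primitive stable* if the linear gap estimate holds uniformly along the axes of primitive elements. *Schottky* means faithful and convex cocompact. The *reduced-word graph* of a basis has the letters $x_i^{\pm1}$ as vertices, with an edge $(a,b)$ whenever $b\ne a^{-1}$.

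**Theorem C.** *Let $d\ge3$ be odd and let $\rho:\mathbb F_d\to\mathrm{PSL}_2(\mathbb R)$. If $\rho$ is discrete and faithful on every proper free factor, then $\rho$ is discrete and faithful. Moreover, the following are equivalent:*

1. *$\rho$ is primitive stable;*
2. *$\rho$ is Schottky on every proper free factor;*
3. *$\rho$ is Schottky;*
4. *$\rho$ is weakly positive for the reduced-word graph of some basis.*

So there is no non-discrete primitive stable representation $\mathbb F_3\to\mathrm{PSL}_2(\mathbb R)$. The question is worded for $\mathrm{PGL}_2(\mathbb R)$ in [KTZ]. Once orientation-reversing isometries are allowed, Minsky's own results give examples; see Remark 9.

**Corollary.** *For odd $d\ge3$, $\mathrm{Aut}(\mathbb F_d)$ acts ergodically on the set of representations $\mathbb F_d\to\mathrm{PSL}_2(\mathbb R)$ with dense image.*

For even $d$ this is false, by Minsky's examples.

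### The positive-quadruple question

Let $a,b$ be loxodromic with positive eigenvalues, and suppose $(b_-,a_+,b_+,a_-)$ is positive. For $n=3$, [KTZ, Theorems 1.7 and 5.6] show that $(a,b)$ defines a weakly positive, hence primitive stable, representation of $\mathbb F_2$. The case $n\ge4$ is left open there.

**Theorem D.** *For every $n\ge4$ there is such a pair for which $ab$ has a non-real eigenvalue. The corresponding representation is not primitive stable.*

## 2. Nested systems and sign-regular matrices

In $\mathbb R^n$ let $F^{(j)}=\langle e_1,\dots,e_j\rangle$ and $H^{(j)}=\langle e_{n-j+1},\dots,e_n\rangle$. For $1\le j<n$ we call these the *endpoint subspaces*. The standard diamond is $D=U_{>0}H$, where $U_{>0}$ is the set of totally positive upper unitriangular matrices.

The set $D$ is connected and invariant under positive diagonal matrices. For $\Phi\in D$, the Plücker coordinates of $\Phi^{(k)}$ are nonzero and have a common sign. Every diamond is standard in some basis.

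Choose such a basis for each $D_a$. For $e=(a,b)$, let $g_e$ be a matrix of $f(a)$, using the basis at $b$ in the source and the basis at $a$ in the target. Let $g_p$ be the product of these matrices along $p$. Then $g_pD\subset D$, and $\alpha_k(g_p)-\alpha_k(f(p))$ is bounded in terms of the bases.

We use two classical facts about an invertible totally nonnegative matrix $g$ [Pi, Chapters 1 and 5]. Its principal minors are positive. If all $g_{j,j+1}$ and $g_{j+1,j}$ are positive, then some power of $g$ is totally positive (Gantmacher–Krein).

**Lemma 1.** *For each $k$ there is a sign $\varepsilon_k(e)$ such that $\varepsilon_k(e)\wedge^kg_e$ has nonnegative entries.*

*Proof.* The positive Plücker vectors of the spaces $\Phi^{(k)}$, $\Phi\in D$, form a connected cone. The matrix $\wedge^kg_e$ maps this cone into itself or into its negative. Acting by positive diagonal matrices shows that every standard basis vector of $\wedge^k\mathbb R^n$ lies in the closure of the cone. ∎

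Normalize so that $\varepsilon_1(e)=1$. The *signature* $(\varepsilon_2,\dots,\varepsilon_n)$ extends multiplicatively to paths. When $k$ is fixed we write
$$M_p=\varepsilon_k(p)\wedge^kg_p\ge0 .$$
Then $M_{pq}=M_pM_q$ and
$$e^{-\alpha_k(g_p)}=\frac{\sigma_2(M_p)}{\sigma_1(M_p)}=\frac{\|\wedge^2M_p\|}{\|M_p\|^2}.\tag{1}$$

Call $p$ *even* if its signature is trivial. In that case $g_p$ is totally nonnegative, so $M_p$ has positive diagonal.

Call $p$ *strict* if all minors of $g_p$ are nonzero. A path containing a strict subpath is strict, because the matrices $M_e$ have no zero row or column.

**Lemma 2.** *If $g_p$ maps an endpoint subspace onto an endpoint subspace, then $p$ lifts to the contact graph. Every lift of an even closed path is closed.*

*Proof.* First, every $g_q$ has positive diagonal or positive antidiagonal. Indeed, its support contains the graph of a permutation. If $\varepsilon_2(q)=1$, nonnegativity of the $2\times2$ minors lets us undo inversions one at a time without leaving the support, until we reach the identity. If $\varepsilon_2(q)=-1$, reverse the columns first.

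Suppose $p=qr$ and $g_pW''=W$, where $W,W''$ are endpoint subspaces of dimension $j$. Let $W'$ be the smallest coordinate subspace containing $g_rW''$. By the first paragraph, $W'$ contains a $j$-dimensional endpoint subspace. By nonnegativity, $g_qW'\subset W$. Hence $\dim W'=j$, and $g_rW''=W'$ is an endpoint subspace. This gives the lift.

If $p$ is even, then $g_p$ has positive diagonal. So $g_pW''=W$ forces $W''=W$. ∎

A *piece* is a contact path or a single edge.

**Lemma 3.** *There is $K$ such that every non-strict path is a concatenation of at most $K$ pieces.*

*Proof.* Call a path *free* if it does not lift to the contact graph. A path containing a free subpath is free.

Let $q$ be even and free, and put $g=g_q$. If $g_{j+1,j}=0$, then the positive diagonal and the nonnegative $2\times2$ minors give $g_{il}=0$ for all $i>j\ge l$. Thus $g$ fixes $F^{(j)}$, contrary to Lemma 2. Similarly $g_{j,j+1}>0$. So a power of $g$ is totally positive.

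It follows that, for each $k$, the matrix $M_q$ is irreducible with positive diagonal. Such a matrix strictly enlarges the support of any nonzero nonnegative vector that is not positive. Its size is at most $2^n$, so a concatenation of $2^n$ even free paths is strict.

Now concatenate $4^n$ free paths. Among the division points, at least $2^n+1$ have initial segments with the same signature. The subpaths between them are even and free, so the concatenation is strict.

Given a non-strict path, repeatedly cut off its shortest free initial segment. This can be done fewer than $4^n$ times. Each segment is a liftable path followed by an edge, and the remainder is liftable. Finally, a path in the contact graph never returns to a strongly connected component that it has left. So a liftable path consists of boundedly many pieces. ∎

## 3. Two estimates, and the proof of Theorem B

For a positive matrix $M$ put
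$$\delta(M)=\max_{I,I',J,J'}\log\frac{M_{IJ}M_{I'J'}}{M_{IJ'}M_{I'J}} .$$
Birkhoff's theorem says that the best Lipschitz constant of $M$ for the Hilbert metric of the positive orthant is $\tau(M)=\tanh(\delta(M)/4)$. Nonnegative invertible matrices are $1$-Lipschitz. See [Se, Chapter 3].

**Lemma 4.** *If $p$ contains edge-disjoint strict subpaths $p_1,\dots,p_z$, then*
$$\alpha_k(g_p)\ge\sum_i\log\coth\big(\delta(M_{p_i})/4\big)-C_n .$$

*Proof.* We may assume $z\ge1$. Then $M=M_p$ is positive and $\tau(M)\le\prod\tau(M_{p_i})$. Each $2\times2$ minor of $M$ has absolute value at most $(1-e^{-\delta(M)})\|M\|^2\le4\tau(M)\|M\|^2$. Apply (1). ∎

**Proof of Theorem B.** Suppose $g_e\overline D\subset D$. Every coordinate subspace belongs to a flag in $\overline D$, so $e$ is strict. By Lemma 4 it suffices to show that $\delta(M_e)=|\log B_k(e)|$.

Order the $k$-subsets of $\{1,\dots,n\}$ componentwise, with least element $\mathbf0$ and greatest element $\mathbf1$. Write $\Delta_{IJ}$ for the minors of $g_e$, and put
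$$Q(I,I';J,J')=\log\frac{\Delta_{IJ}\Delta_{I'J'}}{\Delta_{IJ'}\Delta_{I'J}} .$$
By the definition of the cross ratio, $\log B_k(e)=Q(\mathbf0,\mathbf1;\mathbf0,\mathbf1)$.

Suppose $I'$ and $J'$ are obtained from $I$ and $J$ by increasing one element of each by $1$. Sylvester's identity gives
$$\Delta_{IJ}\Delta_{I'J'}-\Delta_{IJ'}\Delta_{I'J}=\Delta_{I\cap I',J\cap J'}\,\Delta_{I\cup I',J\cup J'} .$$
So in this case $Q$ has the sign $\varepsilon_{k-1}\varepsilon_{k+1}$, where $\varepsilon_0=1$. Multiply $Q$ by this sign, which does not change its maximum. By telescoping, we then have $Q\ge0$ whenever $I\le I'$ and $J\le J'$.

Hence $u(I,J)=Q(\mathbf0,I;\mathbf0,J)$ is nonnegative and nondecreasing in both variables. For arbitrary indices,
$$\begin{aligned}Q(I,I';J,J')&=u(I,J)+u(I',J')-u(I,J')-u(I',J)\\&\le u(I,\mathbf1)+u(\mathbf1,J')-u(I,J')\\&=u(\mathbf1,\mathbf1)-Q(I,\mathbf1;J',\mathbf1)\ \le\ u(\mathbf1,\mathbf1).\end{aligned}$$
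Thus $\delta(M_e)=u(\mathbf1,\mathbf1)=|\log B_k(e)|$. ∎

*Remark.* Theorem A applies to maps that admit no weakly positive system at all. For a weakly positive edge, the sign of $\log B_k(e)$ does not depend on $k$ [KTZ, §3.5], so neither does $\varepsilon_{k-1}\varepsilon_{k+1}$. Along a closed path, the eigenvalues therefore have constant or alternating signs. In contrast, for a loxodromic element with any sign pattern, a high odd power maps a suitable closed diamond into its interior.

The next lemma is a form of [BPS, Lemma 2.5]. We include a short proof.

**Lemma 5.** *Suppose $f$ is Anosov on a set of paths that is closed under taking subpaths. Then there is $\eta>0$ such that $\|M_{pq}\|\ge\eta\|M_p\|\|M_q\|$ whenever $pq$ is in the set.*

*Proof.* For edges $e,e'$ consider the scale-invariant function
$$M\longmapsto\log\frac{\|M_eMM_{e'}\|\,\|M\|}{\|M_eM\|\,\|MM_{e'}\|}.$$
It is Lipschitz on the matrices of norm one, and it vanishes on those of rank one. So it is $O(\sigma_2(M)/\sigma_1(M))$.

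Let $h(i,j)=\log\|M_s\|$, where $s$ consists of the last $i$ edges of $p$ and the first $j$ edges of $q$. By (1),
$$|h(i+1,j+1)+h(i,j)-h(i+1,j)-h(i,j+1)|\le Ce^{-\kappa(i+j)} .$$
Sum over $0\le i<|p|$ and $0\le j<|q|$. The mixed differences telescope to $\log\big(\|M_{pq}\|/(\|M_p\|\|M_q\|)\big)$, which is therefore bounded. ∎

## 4. Proof of Theorem A

Fix $k$. Constants depend only on the nested system. We write $X\gtrsim Y$ if $X\ge\eta Y$ for such a constant $\eta>0$, entrywise in the case of matrices.

Let $c$ be a closed path with $f(c)$ loxodromic, and let $r_c$ be the spectral radius of $M_c$. Then
$$r_c^{-j}M_c^j\longrightarrow P_c=v_c\ell_c ,$$
where $v_c\ge0$ is a column and $\ell_c\ge0$ is a row. The vector $v_c$ represents the attracting $k$-plane, and $\ell_c$ represents the repelling $(n-k)$-plane. So the transversality in (i) says exactly that $\ell_cM_pv_{c'}>0$ for every $k$.

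Suppose all the paths $c^jpc'^j$ belong to a set as in Lemma 5. Apply that lemma twice and let $j\to\infty$. This gives
$$\|P_cM_pP_{c'}\|\ge\eta^2\|M_p\|.\tag{2}$$

### Necessity

Let $f$ be uniformly Anosov. Condition (ii) is immediate. The gap estimate along the paths $c^j$ shows that $f(c)$ is loxodromic, and (2) gives the rest of (i).

### Sufficiency

Assume (i) and (ii).

**Step 1: $f$ is Anosov on all contact paths.** By (ii) we need only treat a full component $Z$. At each vertex $(a,W)$ of $Z$, reverse the basis if $W$ belongs to $H_a$. The matrices $g_e$ along $Z$ become upper triangular. So do the $M_e$, with $k$-subsets ordered lexicographically.

The component $Z$ has at most $2|A|\le N$ vertices, so (i) applies to its simple cycles and simple paths. For a simple cycle $c$, the matrix $M_c$ has a unique largest diagonal entry, at some index $I(c)$. The vector $v_c$ is supported on indices $\le I(c)$, and $\ell_c$ on indices $\ge I(c)$.

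Take a simple path $p$ in $Z$ from $c$ to another simple cycle $c'$. Then $\ell_cM_pv_{c'}>0$ gives $I(c)\le I(c')$. By symmetry, $I(c)=I$ is independent of $c$.

Decompose a path $s$ in $Z$ into simple cycles and a simple path. This shows that, for some $\kappa>0$,
$$(M_s)_{JJ}\le Ce^{-\kappa|s|}(M_s)_{II}\qquad(J\ne I).$$
Hence each diagonal entry of $\wedge^2M_s$ is at most $Ce^{-\kappa|s|}(M_s)_{II}^2$.

The matrix $\wedge^2M_s$ is a product of triangular matrices. Each of its entries is a sum of polynomially many monomials, and each monomial has boundedly many off-diagonal factors. Apply the last bound to the runs of diagonal factors to get
$$\|\wedge^2M_s\|\le C(1+|s|)^Ce^{-\kappa|s|}(M_s)_{II}^2 .$$
Step 1 now follows from (1).

**Step 2: transitions between contact cycles.** Say that $p$ *reduces* to $p'$ if $p'$ is obtained by successively deleting even closed subpaths. The matrices of those subpaths have positive diagonal, so the support of $M_p$ contains that of $M_{p'}$. By Lemma 2, reducing a path in a component gives a path in the same component, with the same endpoints there.

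Label each position on a path by its vertex together with the signature of the initial segment. There are at most $N$ labels, and a subpath between equal labels is even and closed. So every path reduces to one of length less than $N$.

Let $\mathcal C$ be the finite set of even contact cycles of length at most $N$. By (i) and reduction, $\ell_cM_pv_{c'}>0$ for all $c,c'\in\mathcal C$ and every path $p$ joining them. This number is a sum of products of nonnegative numbers from a fixed finite list. Therefore
$$\ell_cM_pv_{c'}\ge e^{-C(1+|p|)}.\tag{3}$$

**Step 3: a rank-one lower bound.** We claim that there is $L\ge1$ such that every contact path $s$ with $|s|\ge2L$ satisfies
$$M_s\gtrsim\|M_s\|\,(M_qv_c)(\ell_{c'}M_{q'}).\tag{4}$$
Here $c,c'\in\mathcal C$, the path $q$ joins the start of $s$ to $c$, the path $q'$ joins $c'$ to the end of $s$, and $|q|,|q'|\le L$.

Choose $j$ such that $M_c^j\gtrsim P_c$ for all $c\in\mathcal C$. If $L$ is large, then on any contact path of length $L$ some label occurs more than $j|\mathcal C|+1$ times. The subpath between two consecutive occurrences reduces to an element of $\mathcal C$. At least $j$ of these elements coincide, and we delete all the others. So the path reduces to one of the form $qc^jq_1$.

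Write $s=s's''s'''$ with $|s'|=|s'''|=L$. Reduce $s'$ to $qc^jq_1$ and $s'''$ to $q_2c'^jq'$, and put $w=q_1s''q_2$. There are only finitely many possibilities for $s'$ and $s'''$, so
$$M_s\gtrsim M_qP_cM_wP_{c'}M_{q'}=(\ell_cM_wv_{c'})\,(M_qv_c)(\ell_{c'}M_{q'}).$$
All the paths $c^iwc'^i$ are contact paths. Step 1 and (2) give $\ell_cM_wv_{c'}\gtrsim\|M_w\|\gtrsim\|M_s\|$. This proves (4).

**Step 4: paths with few pieces.** Let $p$ be a concatenation of $t$ pieces, and let $s_1,\dots,s_r$ be those of length at least $2L$. The other pieces have total length at most $2Lt$.

Substitute (4) for each $M_{s_i}$, and use (3) between consecutive ones. The column and the row that remain at the two ends have norm at least $e^{-Ct}$, because the edge matrices are invertible. Hence
$$\|M_p\|\ge e^{-Ct}\prod_i\|M_{s_i}\|.$$
By submultiplicativity, $\|\wedge^2M_p\|\le e^{Ct}\prod_i\|\wedge^2M_{s_i}\|$. Both bounds also hold when $r=0$. By (1) and Step 1, there are $\kappa,C_1>0$ with
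$$\alpha_k(g_p)\ge\kappa|p|-C_1t.\tag{5}$$

**Step 5: all paths.** Fix an integer $l\ge2C_1K/\kappa$, with $K$ from Lemma 3. Cut a path $p$ of length $m$ into blocks of length $l$ and a shorter remainder. Let $z$ be the number of strict blocks.

By Lemma 3, $p$ is a concatenation of at most $Km/l+l(z+1)$ pieces. So (5) gives
$$\alpha_k(g_p)\ge\kappa m/2-C_1l(z+1).$$
There are finitely many strict paths of length $l$, so Lemma 4 gives a constant $\theta>0$ with
$$\alpha_k(g_p)\ge\theta z-C_n.$$
Use the first estimate if $z+1\le\kappa m/(4C_1l)$, and the second otherwise. Either way we get a uniform linear lower bound in $m$. ∎

## 5. Proof of Theorem C

We use carrier graphs of minimal length, an idea that White [Wh] used for hyperbolic $3$-manifolds. In the plane such a graph inherits a ribbon structure. In odd rank we show that its faces can be filled in to give a complete hyperbolic surface.

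Let $\mathcal N$ be the set of representations $\mathbb F_d\to\mathrm{PSL}_2(\mathbb R)$ that are discrete and faithful on all proper free factors. It is invariant under conjugation and under $\mathrm{Aut}(\mathbb F_d)$.

The set $\mathcal N$ is closed. Indeed, it suffices to consider factors of rank $d-1\ge2$, and a limit of discrete faithful representations of a non-abelian free group is discrete and faithful (Chuckrow, Jørgensen [Jø]).

Every representation in $\mathcal N$ has the following property.

$(*)$ No nontrivial element of a proper free factor fixes a point of $\mathbb H^2$.

### 5.1 Minimal carriers

A *carrier* for $\rho$ consists of a tree $T$ with a free cocompact simplicial action of $\mathbb F_d$, and a $\rho$-equivariant map $\varphi:T\to\mathbb H^2$ that is geodesic or constant on each edge. Its *length* is the sum of the image lengths of the edges of $X=T/\mathbb F_d$.

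Let $\mathcal L(\rho)$ be the infimum of these lengths. It is invariant under conjugation and automorphisms. Any carrier deforms continuously with $\rho$: keep the images of a set of orbit representatives of the vertices fixed. Hence $\mathcal L$ is upper semicontinuous.

**Lemma 6.** *Let $\rho\in\mathcal N$. There are representations $\rho_i$, obtained from $\rho$ by automorphisms and conjugation, that converge to some $\rho_\infty\in\mathcal N$ having a carrier of minimal length. This carrier can be chosen trivalent, with edges of positive length meeting at angles $2\pi/3$.*

*Proof.* Take a minimizing sequence of carriers for $\rho$. By pruning and straightening, we may assume that all valences are at least three. There are then finitely many possible quotient graphs.

Pass to a subsequence, apply automorphisms and conjugate. We obtain carriers $\varphi_i$ for representations $\rho_i$, all defined on the same tree and all sending a base vertex to the same point. Their lengths are bounded, so along a further subsequence $\rho_i\to\rho_\infty$ and $\varphi_i\to\varphi$. The length of $\varphi$ is
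$$\mathcal L(\rho)=\lim\mathcal L(\rho_i)\le\mathcal L(\rho_\infty).$$
So $\varphi$ is minimal.

Among the minimal carriers for $\rho_\infty$, choose one for which $X$ has fewest edges. A loop of length zero would violate $(*)$, and any other edge of length zero could be collapsed. Vertices of valence one or two could be removed.

Suppose two edges meet at an angle $\vartheta<2\pi/3$. Pull their common endpoint along the bisector, joining it to the old vertex by a new edge, and do this equivariantly. The derivative of the length is $1-2\cos(\vartheta/2)<0$, which is impossible. So all angles are at least $2\pi/3$. In the plane this forces valence three and equality of the angles. ∎

### 5.2 Boundary walks

Fix the carrier $(T,\varphi)$ given by Lemma 6, and give $T$ the induced edge lengths. The orientation of $\mathbb H^2$ gives an invariant cyclic order at each vertex. Thus $X$ is the spine of a compact oriented surface.

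The boundary components of this surface correspond to the *boundary walks*, the closed walks in $X$ that always turn left. Each directed edge occurs exactly once in exactly one boundary walk.

If the surface has genus $h$ and $b$ boundary components, then $1-d=2-2h-b$. **Since $d$ is odd, $b\ge2$.**

It follows that each boundary walk crosses some edge exactly once. Otherwise it would use each of its edges in both directions. It would then use all three edges at each of its vertices, and by connectedness all directed edges of $X$, so $b=1$.

An edge crossed exactly once by a closed walk is non-separating. Choosing a maximal tree that avoids this edge shows that each boundary walk represents a primitive element.

Lift a boundary walk of length $P$ to a line $\beta:\mathbb R\to T$, parametrized by arclength. Then $\beta(t+P)=\gamma\beta(t)$ for a primitive element $\gamma$.

**Lemma 7.** *The curve $\varphi\circ\beta$ is injective on every closed interval of length $P$.*

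*Proof.* Suppose $\varphi\beta(s)=\varphi\beta(t)$ with $0<t-s\le P$. Let $\omega$ be the projection of $\beta|_{[s,t]}$ to $X$, and subdivide $X$ at its endpoints. The path $\omega$ uses each directed edge at most once.

Suppose it crosses some edge $e$ exactly once. Attach a new edge $e'$ joining the endpoints of $\omega$, and a $2$-cell along $\omega e'^{-1}$. The resulting complex collapses both onto $X$ and onto $X'=(X\setminus e)\cup e'$.

So $\pi_1X'=\mathbb F_d$, and the universal cover of $X'$ has the same vertices as $T$. The lifts of $e'$ join the translates of the pair $\beta(s),\beta(t)$. Keeping $\varphi$ on the vertices gives a carrier in which $e$ has disappeared and $e'$ has length zero. This contradicts minimality.

Hence $\omega$ crosses each edge zero or two times. It is zero as a chain modulo $2$, so its endpoints coincide. Therefore $\beta(t)=x\beta(s)$ for some $x\in\mathbb F_d$. We have $x\ne1$ because $\beta$ is injective, and $\rho_\infty(x)$ fixes $\varphi\beta(s)$.

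Take an edge that the whole boundary walk crosses exactly once. The path $\omega$ crosses it at most once, and hence not at all. This edge is non-separating, so $x$ lies in a proper free factor. This contradicts $(*)$. ∎

**Lemma 8.** *Let $c:\mathbb R\to\mathbb H^2$ be piecewise geodesic, with $c(t+P)=gc(t)$ for a hyperbolic or parabolic $g\in\mathrm{PSL}_2(\mathbb R)$. Suppose that $c$ has corners, that it turns left by an angle in $(0,\pi)$ at each of them, and that it is injective on every closed interval of length $P$. Then $c$ is a proper embedding, and the closed region on its left, modulo $\langle g\rangle$, is a half-open annulus.*

*Proof.* Identify $\mathbb H^2$ conformally, preserving orientation, with a horizontal strip or half-plane in $\mathbb C$ on which $g$ is a translation to the right. In this model the vertical lines are geodesics.

Let $\psi(t)\in\mathbb R$ be the Euclidean direction of $c$, chosen to be continuous along edges and to jump by the turning angle at corners. Then $\psi(t+P)-\psi(t)=2\pi\nu$ for a fixed integer $\nu$.

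We first show that $\nu\le0$, using Hopf's secant argument. Choose $t_0$ where $\operatorname{Im}c$ is minimal, and put $t_1=t_0+P$. By injectivity, $\arg(c(t)-c(s))$ has a continuous real lift $\Theta(s,t)$ on $\{t_0\le s<t\le t_1\}$. The turning angles are less than $\pi$, so we can choose the lift with
$$\lim_{t\downarrow s}\Theta(s,t)=\psi(s+),\qquad\lim_{s\uparrow t}\Theta(s,t)=\psi(t-).$$

No point of the curve is lower than $c(t_0)$. After shifting $\psi$ and $\Theta$ by a multiple of $2\pi$, we therefore have $\Theta(t_0,t)\in[0,\pi]$ for all $t$. In particular $\Theta(t_0,t_1)=0$. No point is lower than $c(t_1)$ either, so $\Theta(s,t_1)\in[-\pi,0]$ for all $s$.

Thus $\psi(t_0+)\ge0$ and $\psi(t_1-)\le0$. Hence $2\pi\nu=\psi(t_1+)-\psi(t_0+)<\pi$, and so $\nu\le0$.

Now partition $\mathbb R$ into ordered cells: the points of $\frac\pi2+\pi\mathbb Z$ and the open intervals between them. A geodesic is either vertical or nowhere vertical, so the cell containing $\psi(t)$ is constant along each edge. At a corner it can only increase. Since $\nu\le0$, the cell is constant on all of $\mathbb R$. It is not a single point, because $c$ has corners.

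So $\operatorname{Re}c$ is strictly monotone, and $c$ is the graph of a continuous periodic function. The lemma follows. ∎

### 5.3 Completing the surface

Let $\rho\in\mathcal N$, and take $\rho_i\to\rho_\infty$ and $(T,\varphi)$ as above. Deform $\varphi$ to carriers $\varphi_i'\to\varphi$ for $\rho_i$. For large $i$ the cyclic orders are unchanged, and the three angles at each vertex lie in $(0,\pi)$ and sum to $2\pi$.

The conclusion of Lemma 7 also persists for large $i$. For parameters closer together than the shortest edge length, this follows from the condition on the angles. For the remaining pairs of parameters it follows from periodicity and compactness.

Each boundary element $\gamma$ is primitive, so $\rho_i(\gamma)$ is hyperbolic or parabolic by $(*)$. Lemma 8 therefore gives a hyperbolic half-open annulus for each boundary walk. This annulus is complete, and its boundary is a compact polygon with one side for each directed edge of the walk.

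Glue the sides that correspond to opposite directed edges. At each vertex three corners fit together with total angle $2\pi$. The result is a complete hyperbolic surface without boundary that deformation retracts onto $X$. Its developing map extends $\varphi_i'$, so its holonomy is $\rho_i$.

Hence $\rho_i$ is discrete and faithful, and so is $\rho$. This proves the first assertion of Theorem C. We turn to the equivalences.

$(1)\Rightarrow(2)$. This is [Mi, Lemma 3.2(3)].

$(2)\Rightarrow(3)$. Under (2), primitive elements have hyperbolic image. The ends of the surface just built correspond to primitive elements, so none of them is a cusp. A finitely generated Fuchsian group without cusps is convex cocompact.

$(3)\Rightarrow(4)$. Cut the convex core into a disc along $d$ disjoint geodesic arcs orthogonal to its boundary, and extend these arcs through the funnels. This gives a fundamental domain bounded by $2d$ geodesics with disjoint closures, paired by the elements of a basis. The complementary half-planes bound open arcs $D_a\subset\partial\mathbb H^2$ with $\rho(a)\overline{D_b}\subset D_a$ for $b\ne a^{-1}$. These arcs form a weakly positive system.

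$(4)\Rightarrow(1)$. Theorem A gives the gap estimate for all reduced words. ∎

**Proof of the Corollary.** A representation is *redundant* if some proper free factor has dense image. Gelander and Minsky [GM, Theorem 2.1] proved that $\mathrm{Aut}(\mathbb F_d)$ acts ergodically, for Haar measure, on the redundant representations into $\mathrm{SL}_2(\mathbb R)$. The same follows for $\mathrm{PSL}_2(\mathbb R)$ by projecting.

Almost every representation is faithful. By Theorem C, a faithful representation with dense image is non-discrete on some free factor of rank $d-1$. The image of that factor is non-abelian free, hence Zariski dense. Being non-discrete, it is dense. So the representation is redundant. ∎

**Remark 9 (orientation is essential).** Let $d\ge3$, and let $\rho_0:\mathbb F_d\to\mathrm{PGL}_2(\mathbb R)\subset\mathrm{PSL}_2(\mathbb C)$ be the holonomy of a finite-area non-orientable surface with one cusp $w=x_1^2\cdots x_d^2$. The Whitehead graph of $w$ is a cycle through all $2d$ vertices, so $w$ is blocking in the sense of [Mi, §4]. A discrete, faithful, geometrically finite representation whose only cusp is blocking is primitive stable [Mi, Theorem 4.1]. So $\rho_0$ is primitive stable.

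Squaring is a local diffeomorphism at the glide reflection $\rho_0(x_1)$. A small change of that generator therefore makes the image of $w$ elliptic of infinite order. Primitive stability is an open condition, so we obtain non-discrete primitive stable representations into $\mathrm{PGL}_2(\mathbb R)$.

## 6. Proof of Theorem D

Consider the $n\times n$ matrices
$$X=\mathrm{diag}(2,0,0,-2,\dots,-2),\qquad Y=\begin{pmatrix}-1&1&-1&1\\1&-1&1&-1\\1&1&1&1\\1&1&1&1\end{pmatrix}\oplus(-2I_{n-4}).$$
The upper $4\times4$ block of $X+Y$ has characteristic polynomial $(\lambda^2-2)^2+4$, which has no real root.

The vectors
$$e_3+e_4,\quad e_2-e_4,\quad e_1-e_3,\quad e_1-e_2,\quad e_5,\ \dots,\ e_n$$
form an eigenbasis of $Y$, with eigenvalues $2,0,0,-2,\dots,-2$. Let $\Psi_+$ be the flag of this ordered basis, and $\Psi_-$ the flag of the reversed basis. The same two flags are generated, respectively, by
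$$e_3+e_4,\ \ e_2+e_3,\ \ e_1+e_2,\ \ e_1,\ \ e_5,\dots,e_n$$
and by
$$e_n,\dots,e_5,\ \ e_1-e_2,\ \ e_2-e_3,\ \ e_3-e_4,\ \ e_4 .$$

Put $S=\mathrm{diag}(1,-1,1,\dots)$. From these lists, every subspace of $\Psi_+$ and of $S\Psi_-$ has nonnegative Plücker coordinates, up to a common sign. For complete flags this property characterizes $\overline D$ [BK, Theorem 1.1]. So there are flags $\Phi_+\in D$ and $\Phi_-\in SD$ arbitrarily close to $\Psi_+$ and $\Psi_-$.

Jacobi's formula for the minors of an inverse gives $SU_{>0}S=U_{>0}^{-1}$. So $\Phi_+=uH$ and $\Phi_-=v^{-1}H$ with $u,v\in U_{>0}$. The quadruple
$$v\cdot(\Phi_-,H,\Phi_+,F)=(H,vH,vuH,F)$$
is positive by definition. By dihedral symmetry, $(\Phi_-,F,\Phi_+,H)$ is positive.

Choose a diagonal matrix $X'$ close to $X$, with strictly decreasing entries. Let $Y'$ have the same eigenvalues, in the same order, on the lines $\Phi_+^{(j)}\cap\Phi_-^{(n-j+1)}$. If all the approximations are close enough, then $Y'$ is close to $Y$, and $X'+Y'$ has a non-real eigenvalue.

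For $t>0$ put $a=e^{tX'}$ and $b=e^{tY'}$. These are loxodromic with positive eigenvalues, and $(b_-,a_+,b_+,a_-)=(\Phi_-,F,\Phi_+,H)$ is positive. As $t\to0$ we have $(ab-I)/t\to X'+Y'$. So $ab$ has a non-real eigenvalue for small $t$.

Two eigenvalues of $ab$ then have equal modulus, so $\alpha_k((ab)^j)=o(j)$ for some $k$. The product of the two generators is primitive, so the representation is not primitive stable. By [KTZ, Proposition 5.3], the weak positivity conclusion of [KTZ, Theorem 5.6] fails as well. ∎
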